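\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sP}{\mathcal P}
\newcommand{\sU}{\mathcal U}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\rev}{\overleftarrow}
\newcommand{\bsq}{~~~\rule{.8ex}{1ex}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\large\bf Trace Functions of Words in Free Groups:}\\
{\large\bf Almost All Closed Geodesics Have Minimal Multiplicity}\\ \bigskip
{\bf ABSTRACT}
\end{center}

Two elements of a free group $F_r$ are trace equivalent if their traces agree in every representation into $SL_2(\CC)$. Horowitz showed that an equivalence class can contain arbitrarily many conjugacy classes. This paper shows that such behavior is exceptional. For every $r\ge2$, almost every word is determined by its trace function up to conjugation, inversion and, when $r=2$, reversal. The exceptions of length at most $n$ form a proportion $O(n^{-A})$ for every $A$. It follows that on a generic compact hyperbolic surface with nonempty geodesic boundary, almost every closed geodesic shares its length with no other, or with exactly one other if the Euler characteristic is $-1$. The proof expands the zeros of the trace near a root of unity and reads the word from them by a Euclidean algorithm.

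\section{Introduction}

We study the trace functions
\begin{equation}
\tau_w(\rho)=\operatorname{tr}\rho(w),\qquad \rho\in\operatorname{Hom}(F_r,SL_2(\CC)),
\end{equation}
of elements $w$ of the free group of rank $r\ge2$. Call $w$ and $w'$ \emph{trace equivalent} if $\tau_w=\tau_{w'}$. Conjugation and inversion do not change $\tau_w$. When $r=2$, neither does passing to the reversed word $\rev w$, see \cite{Ho72}. We call $w$ \emph{rigid} if every element trace equivalent to it is conjugate to $w^{\pm1}$ or, when $r=2$, to $\rev w^{\,\pm1}$.

On a hyperbolic surface the closed geodesic in the class of $w$ has length $\ell$ given by
\begin{equation}\label{cosh}
2\cosh(\ell/2)=|\tau_w(\rho)|,
\end{equation}
where $\rho$ is the holonomy. Trace equivalent words therefore produce multiplicities in the length spectrum that no deformation removes. Horowitz \cite{Ho72} constructed arbitrarily large families of pairwise nonconjugate, trace equivalent words, and Randol \cite{Ra80} deduced that the multiplicities are unbounded on every compact surface. These words are very special, which leaves the following question.

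\medskip\noindent{\bf Problem.} \emph{Are almost all conjugacy classes rigid? On a generic hyperbolic surface, do almost all closed geodesics have the least multiplicity that symmetry allows?}\medskip

\noindent Semiclassical computations of spectral statistics, going back to Berry \cite{Be85}, take a positive answer as a working assumption. We prove it for free groups of all ranks, and hence for all compact orientable surfaces with nonempty boundary. Closed surfaces are not covered.

The method comes from work of Lagarias and Rains \cite[\S4]{LR05} on a different subject, the rotation intervals of a piecewise-linear plane map. For a transcendental parameter, they turn a coincidence into an identity between continuant polynomials indexed by a symbol sequence. They control this identity through the cyclotomic factors of a Chebyshev polynomial. They then run the Euclidean algorithm from both ends of the sequence, which recovers the symbols one at a time and leaves reversal as the only source of coincidences.

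We follow the same plan, with one new difficulty. The Euclidean algorithm needs a \emph{pair} of consecutive continuants, and a trace is a single polynomial. We show that a syllable $a^p$ of the word gives the trace a zero near the root of unity $e^{\pi i/p}$. The expansion of this zero records the difference of two continued fractions, one running in each direction from the syllable. This difference replaces the missing pair.

The results are stated in \S2. The algebraic tools are in \S3 and the counting estimates in \S4. The reconstruction is carried out in \S5, and \S6 lists open questions.

The closest earlier work is that of Ginzburg and Rudnick \cite{GR98}. They proved rigidity for words in $F_2$ whose exponents satisfy a non-singularity condition on subset sums. The condition forces the exponents of each generator to be distinct, so it holds for an exponentially small proportion of words. Horowitz \cite{Ho72} already used the Chebyshev factors of a leading coefficient, as in Lemma~\ref{trace} below, to recover the exponents up to order and sign. McShane and Parlier \cite{MP08} showed that \emph{simple} closed geodesics generically have distinct lengths, but these too are exponentially rare. For more on trace equivalence see \cite{An03,KLSS07,LLM17,Le03}. We know of no earlier proof that even a positive proportion of words are rigid.

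Two further ideas are borrowed. Lemmas~\ref{glue} and~\ref{count} are ultrametric versions of the decoupling of nonresonant regions in localization theory \cite{FS83}. The left--right ambiguity that we resolve in \S5 also arises in reconstructing a string from its substring compositions \cite{ADMOP15}.

\paragraph{Notation.} The basis of $F_r$ is $a,b,c,\dots$, and $H$ is the subgroup generated by the basis elements other than $a$. Words are reduced, and conjugacy classes are identified with cyclic words. We write $X\ll Y$ for $X=O(Y)$, and $X\asymp Y$ if $X\ll Y\ll X$.

\section{Summary of Results}

By a \emph{length function} $\ell$ we mean either the cyclically reduced word length, or the translation length in hyperbolic space for a faithful convex cocompact representation $F_r\to SL_2(\CC)$. The main result is the following.

\begin{theorem}\label{main}
Let $r\ge2$, let $\ell$ be a length function on $F_r$, and let $A>0$. Among the conjugacy classes with $\ell(w)\le n$, the proportion that are not rigid is $O(n^{-A})$.
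\end{theorem}

Let $X$ be a compact orientable hyperbolic surface with nonempty geodesic boundary. Its fundamental group is free of rank $r=1-\chi(X)$. Call $X$ \emph{generic} if the traces of its holonomy generate a field of transcendence degree $3r-3$ over $\QQ$, the largest possible value. This holds outside a countable union of proper analytic subsets of Teichm\"uller space, where boundary lengths are allowed to vary. The \emph{multiplicity} of a closed geodesic is the number of unoriented closed geodesics having its length.

\begin{theorem}\label{surf}
Let $X$ be generic. Put $\mu=2$ if $\chi(X)=-1$, and $\mu=1$ otherwise.

(1) For every $A>0$, all but a proportion $O(n^{-A})$ of the closed geodesics of length at most $n$ have multiplicity exactly $\mu$.

(2) The number of distinct lengths up to $n$ is asymptotic to $e^{\delta n}/(2\mu\delta n)$, where $\delta$ is the dimension of the limit set.
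\end{theorem}

Both results come from a deterministic statement. In \S4 we define \emph{typical} words by five conditions, and show that almost all words satisfy them (Theorem~\ref{typ}). In \S5 we show that two typical words can be trace equivalent only through the obvious symmetries (Theorem~\ref{recon}).

\section{Continuants and Their Roots}

A cyclic word involving $a$ and some other generator has the form
\[
w=a^{i_1}g_1a^{i_2}g_2\cdots a^{i_m}g_m,\qquad i_s\ne0,\quad g_s\in H\setminus\{1\}.
\]
The $a^{i_s}$ and $g_s$ are its \emph{syllables}, and the indices $s\in\ZZ/m\ZZ$ are its \emph{sites}. We assume $m\ge3$.

Let $\kappa$ be the field of rational functions on $\operatorname{Hom}(H,SL_2(\CC))$, so that each $g\in H$ is a matrix over $\kappa$. Let $C_g$ be its lower left entry. A Schottky representation in which no nontrivial element fixes $\infty$ shows that $C_g\ne0$ for $g\ne1$. The points $x_g=g(\infty)\in\kappa$ satisfy
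\begin{equation}\label{diffx}
x_g-x_{g'}=\frac{C_{g^{-1}g'}}{C_gC_{g'}}.
\end{equation}
With indeterminates $\la,\ep$ we represent $a$ by setting
\[
a^i=\begin{pmatrix}\la^i&[i]/\ep\\0&\la^{-i}\end{pmatrix},\qquad [i]=\frac{\la^i-\la^{-i}}{\la-\la^{-1}}.
\]
Write $C_s=C_{g_s}$. Give the site $s$ and the edge $(s,s+1)$ the weights
\[
d_s=[i_s]+\ep\bigl(\la^{i_s}x_{g_s}-\la^{-i_s}x_{g_{s-1}^{-1}}\bigr),\qquad
e_s=\ep^2\la^{i_s-i_{s+1}}C_s^{-2}.
\]
A matching has weight $\prod(-e_s)\prod d_s$, the products being over its edges and its unmatched sites. Let $Z_w$ be the total weight of the matchings of the cycle. For an interval of sites $I=[s,t]$, let $K(I)=K[s,t]$ be the total weight of the matchings of the path $I$, with $K(\emptyset)=1$. This is a continuant:
\begin{equation}\label{rec}
K[s,t]=d_sK[s+1,t]-e_sK[s+2,t].
\end{equation}
Modulo $\ep$, both $Z_w$ and $K(I)$ reduce to the product of the $[i_s]$ over their sites. Passing to $w^{-1}$ reverses the order of the sites, negates each $d_s$ and preserves each $e_s$. It therefore changes $K(I)$ only by a sign.

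\begin{lemma}\label{trace}
The trace of $w$ is $\ep^{-m}C_1\cdots C_mZ_w$. Hence trace equivalent words have the same $m$, and their polynomials $Z_w$ differ by a factor in $\kappa^\times$.
\end{lemma}

\paragraph{Proof.} Substitute
\[
g=\begin{pmatrix}1&x_g\\0&1\end{pmatrix}\begin{pmatrix}0&-C_g^{-1}\\C_g&0\end{pmatrix}\begin{pmatrix}1&-x_{g^{-1}}\\0&1\end{pmatrix}
\]
for each $g_s$, and absorb the unipotent factors into the neighboring powers of $a$. This conjugates $w$ to
\[
\prod_{s=1}^m\frac{C_s}{\ep}\begin{pmatrix}d_s&-\ep\la^{i_s}C_s^{-2}\\ \ep\la^{-i_s}&0\end{pmatrix}.
\]
Expanding the trace gives the sum over matchings. The last assertion follows since $Z_w\not\equiv0\pmod\ep$.\bsq

\medskip
For the rest of this section fix integers $p,R,D\ge3$, and put $h=R/D$ and $\zeta=e^{\pi i/p}$. Let $v$ be the valuation on an algebraic closure of $\kappa((\ep))$ with $v(\ep)=1$, and set
\[
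\DD=\{z:\ v(z-\zeta)>0\}.
\]
A \emph{root} of a Laurent polynomial in $\la$ will always mean a root in $\DD$, counted with multiplicity. Two points $y,z\in\DD$ are \emph{close} if $v(y-z)\ge h$. This is an equivalence relation.

A site $s$ is a \emph{mark} if $p\mid i_s$. The function $[i_s]$ has a simple zero at $\zeta$ if $s$ is a mark, and does not vanish there otherwise. So if $f$ is $K(I)$ or $Z_w$, it has one root for each mark among its sites, and
\begin{equation}\label{val}
v(f(z))=\sum_{\text{roots }y}v(z-y),\qquad z\in\DD.
\end{equation}
At every point of $\DD$ we have $v(d_s)\ge0$ and $v(e_s)=2$, and $v(d_s)=0$ if $s$ is unmarked.

A \emph{block} is an interval containing between $1$ and $D$ marks, none of them among its first $R$ or last $R$ sites.

\begin{lemma}\label{glue}
Evaluate at a point $z\in\DD$. Suppose that an interval $J$, or the whole cycle, is cut into pieces, each of which is a single unmarked site or a block $I$ with $v(K(I))\le R$. Then the valuation of $K(J)$, respectively $Z_w$, is the sum of the $v(K(I))$ over the blocks. Deleting the first site of $J$ does not lower the valuation of $K(J)$.
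\end{lemma}

\paragraph{Proof.} Let $I=[s_0,t]$ be a block and put $k_s=v(K[s,t])\ge0$. For $s_0\le s<s_0+R$, the recurrence (\ref{rec}) gives $k_{s+1}\ge\min(k_s,k_{s+2}+2)$. Downward induction from $s=s_0+R$ yields
\[
k_{s+1}\ge\min\bigl(k_s,\,2(s_0+R-s)\bigr).
\]
In particular $k_{s_0+1}\ge\min(k_{s_0},2R)$. The same argument applies at the other end. Thus deleting one or both end sites of a piece never lowers the valuation of its continuant.

Now sort the matchings according to the edges they use between pieces. Those using none contribute the product of the continuants of the pieces. Every other group contributes a term of larger valuation, because $v(e_s)=2$. The same expansion proves the last assertion.\bsq

\begin{lemma}\label{count}
Suppose that the marks of $w$ are covered by disjoint blocks, and let $z_0\in\DD$. Then $Z_w$ has as many roots close to $z_0$ as the continuants of these blocks have together.
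\end{lemma}

\paragraph{Proof.} Let $0<t\le h$ be rational. The residue field is infinite, so there is a $z\in\DD$ with $v(z-y)=\min(t,v(y-z_0))$ for each of the finitely many roots $y$ concerned. By (\ref{val}) every block has $v(K(I)(z))\le Dh=R$. Lemma~\ref{glue} now shows that
\[
\sum_y\min\bigl(t,v(y-z_0)\bigr)
\]
is the same for the two collections of roots. Compare left derivatives at $t=h$.\bsq

\medskip
We turn to the Euclidean algorithm. Single out a site $0$, and let $M=R$ or $M=m-1$. Define the rational functions
\[
G_s=\frac{K[s,M]}{K[s+1,M]}\quad(1\le s\le M),\qquad
\xi_s=x_{g_s}-\frac{\ep\la^{-i_{s+1}}}{C_s^2\,G_{s+1}}\quad(0\le s<M).
\]
Put $\xi^+=\xi_0$. Let $\xi^-$ be the same quantity for $w^{-1}$ at the same site, and set
\[
\Phi=[i_0]+\ep(\la^{i_0}\xi^+-\la^{-i_0}\xi^-).
\]
Sorting matchings by what happens at site $0$ gives
\begin{equation}\label{schur}
\begin{aligned}
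Z_w&=K[1,m-1]\,\Phi&&\text{if }M=m-1,\\
K[-R,R]&=K[-R,-1]\,K[1,R]\,\Phi&&\text{if }M=R.
\end{aligned}
\end{equation}

Primes will refer to a second word $w'$ with its own site $0$. The two words \emph{agree to depth $k$ on the right} if $g_{s-1}=g'_{s-1}$ and $i_s=i'_s$ for $1\le s\le k$. Agreement on the left is defined by passing to inverses, and the next lemma applies on that side as well.

\begin{lemma}\label{euclid}
If $w$ and $w'$ agree to depth $k<M$ on the right, then
\begin{equation}\label{wr}
\xi^+-\xi'^+=\frac{\ep^{2k}\,(\xi_k-\xi'_k)}{\prod_{s=1}^kC_{s-1}^2G_sG'_s}.
\end{equation}
Suppose also that site $k+1$ is unmarked in both words, and that at $z\in\DD$ the values $G_{k+1},G'_{k+1}$ have the same residues as $[i_{k+1}],[i'_{k+1}]$. Then $v(\xi_k-\xi_k')\ge0$ at $z$, and the leading term of $\xi_k-\xi'_k$ is

(1) $x_{g_k}-x_{g'_k}$, if $g_k\ne g'_k$;

(2) a nonzero complex multiple of $\ep C_k^{-2}$, if $g_k=g'_k$ and $i_{k+1}\not\equiv i'_{k+1}\pmod p$.
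\end{lemma}

\paragraph{Proof.} By (\ref{rec}), $G_s=[i_s]+\ep(\la^{i_s}\xi_s-\la^{-i_s}x_{g_{s-1}^{-1}})$ for $s<M$. So for $1\le s\le k$ we have $G_s-G'_s=\ep\la^{i_s}(\xi_s-\xi'_s)$, and hence
\[
\xi_{s-1}-\xi'_{s-1}=\frac{\ep^2(\xi_s-\xi'_s)}{C_{s-1}^2G_sG'_s}.
\]
This proves (\ref{wr}). Part (1) follows from (\ref{diffx}). For (2), the value of $\la^{-i}/[i]$ at $\zeta$ is $(\zeta-\zeta^{-1})/(\zeta^{2i}-1)$, which determines $i$ modulo $p$.\bsq

\medskip
A mark $s$ is \emph{clean} if $|i_s|=p$ and $|i_t|<p/2$ whenever $0<|t-s|\le3R$. Its \emph{root} is the unique root of $K[s-R,s+R]$. This depends only on its \emph{window}, the subword $g_{s-R-1}a^{i_{s-R}}\cdots a^{i_{s+R}}g_{s+R}$.

\begin{lemma}\label{clean}
(1) Let site $0$ be a clean mark of both $w$ and $w'$, with $i_0=i_0'$ and with close roots $z,z'$. Take $M=R$ and evaluate at $z$. Then
\begin{equation}\label{bal}
v\bigl(z^{2i_0}(\xi^+-\xi'^+)-(\xi^--\xi'^-)\bigr)\ge h-1.
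\end{equation}
If the depth of agreement on one side is exactly $k<R$, the difference $\xi^\pm-\xi'^\pm$ on that side has valuation $2k$ or $2k+1$. For greater depths its valuation is at least $2R-2$.

(2) The root of a clean mark is unchanged when the word is inverted. If $r=2$, reversing the word replaces this root by a close one.
\end{lemma}

\paragraph{Proof.} (1) By (\ref{val}) and (\ref{schur}), $\Phi(z)=0$ and $v(\Phi'(z))\ge h$. Subtracting gives (\ref{bal}). The sites $1,\dots,R$ are unmarked, so each $G_s$ has the same nonzero residue as $[i_s]$. Distinct exponents of absolute value below $p/2$ are incongruent modulo $p$. Lemma~\ref{euclid} gives the remaining claims.

(2) Inversion changes continuants only by a sign. For reversal, let $u$ be the cyclic word consisting of the window and one more letter $a$. By Lemma~\ref{count}, the only root of $Z_u$ is close to the root of the mark. The same holds for $\rev u$ and the reversed window, and $\tau_u=\tau_{\rev u}$.\bsq

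\medskip
The last lemma is the point at which rank two differs from the others. Put $g_*=b$ if $r=2$, and $g_*=c$ if $r\ge3$.

\begin{lemma}\label{first}
Let $j\ge2$, and suppose that $f,g\in H\setminus\{1\}$ satisfy
\[
x_g-x_{f^{-1}}=x_{b^j}-x_{g_*^{-1}}.
\]
Then $(f,g)=(g_*,b^j)$, or else $r=2$ and $(f,g)=(b^j,g_*)$.
\end{lemma}

\paragraph{Proof.} Realize $H$ as a Schottky group whose generators have finite fixed points and transcendental multipliers. Conjugating by $u\mapsto1/(u-y)$ turns $x_g$ into $1/(g(y)-y)$, so the hypothesis is an identity of rational functions of $y$.

Let $y_0$ be a fixed point of $b$, with multiplier $q$. Its stabilizer is $\langle b\rangle$. Hence $1/(g(y)-y)$ is regular at $y_0$ unless $g=b^l$, in which case its residue there is $\psi_l-\frac12$, where
\[
\psi_l=\frac1{q^l-1}+\frac12=-\psi_{-l}.
\]
The numbers $1,\psi_1,\psi_2,\dots$ are linearly independent over $\QQ$. Indeed, as a function of $q$, $\psi_l$ has a pole at the primitive $l$-th roots of unity, and its predecessors do not.

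If $r=2$, write $g=b^l$ and $f=b^{l'}$. Then $\psi_l+\psi_{l'}=\psi_j+\psi_1$, so $\{l,l'\}=\{j,1\}$.

If $r\ge3$, the poles at the fixed points of $b$ and $c$ force one of $f,g$ into $\langle b\rangle$ and the other into $\langle c\rangle$. The case $f=b^l$ would give $\psi_l+\frac12=\psi_j-\frac12$, which is impossible. So $g=b^l$ with $\psi_l=\psi_j$, that is, $g=b^j$. The same computation at a fixed point of $c$ gives $f=c$.\bsq

\section{Typical Words}

Fix $\ell$ and $A$; implied constants may depend on both. Let $\tilde\ell(u)$ be the word length of $u$, or the distance by which $u$ moves a base point, according to the type of $\ell$. The orbit map of a convex cocompact group is a quasi-isometric embedding. Hence $\tilde\ell(u)\asymp|u|$, and
\[
\tilde\ell(uu')=\tilde\ell(u)+\tilde\ell(u')+O(1)
\]
for reduced products. It follows that $\ell(u)=\tilde\ell(u)+O(1)$ when $u$ is cyclically reduced.

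There are a number $\delta>0$ and a probability measure $\nu$ on infinite reduced words for which the set of words beginning with $u$ has measure
\[
\nu[u]\asymp e^{-\delta\tilde\ell(u)}.
\]
This is the Patterson--Sullivan measure \cite{Su79}. To obtain it directly, note that the sums $S_N=\sum_{|u|=N}e^{-\delta\tilde\ell(u)}$ satisfy $S_{N+N'}\asymp S_NS_{N'}$. Choose $\delta$ so that $S_N\asymp1$, and take a limit point of the normalized weights.

Conditionally on any initial segment, a $\nu$-random word has these properties.
\begin{itemize}
\item Each admissible next letter has probability between $c_0$ and $1-c_0$, for a constant $c_0>0$.
\item A given word $u$ occurs at a given later position with probability $O(\nu[u])$.
\item With probability $\gg\nu[u]$, the next letters are one connecting letter followed by $u$.
\end{itemize}
Also $\nu[a^i]\asymp e^{-\alpha|i|}$ and $\nu[b^i]\asymp e^{-\beta|i|}$, where $\alpha=\delta\ell(a)$ and $\beta=\delta\ell(b)$.

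We transfer probabilities to conjugacy classes as follows. There are $\gg e^{\delta n}/n$ classes with $\ell\le n$. To see this, stop the random word when $\tilde\ell$ first exceeds $n$ minus a large constant. The possible outcomes have measure $\asymp e^{-\delta n}$ each. One more letter makes each of them cyclically reduced, and a class arises $O(n)$ times.

For a small constant $c_1>0$, the classes with fewer than $c_1n$ letters form an exponentially small proportion. The others have $N\asymp n$ letters. An event of probability $P$ concerning the first $N$ letters contains $O(Pe^{\delta n})$ words with $\tilde\ell\le n+O(1)$. Summing over $N$, we obtain the following principle.

\begin{quote}
$(\ast)$ Suppose that for each $N\asymp n$, every $N$-letter class in a given set has a rotation lying in a fixed event of probability $O(n^{-A-2})$. Then the set makes up a proportion $O(n^{-A})$ of the classes with $\ell\le n$.
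\end{quote}

Put $\sigma=10^{-3}$ and $D=\lceil2(A+3)/\sigma\rceil$. We use the notions of \S3 at two scales. The \emph{coarse pair} $(p,R)=(p_*,R_*)$, and an exponent $j$, are given by
\[
p_*=\Bigl\lceil\frac{3\log n}{4\alpha}\Bigr\rceil,\qquad R_*=\lfloor n^{10\sigma}\rfloor,\qquad j=\Bigl\lceil\frac{\log n}{5\beta}\Bigr\rceil.
\]
The \emph{fine pairs} are $(p,R_0)$ for $p\in\sP$, where
\[
p_0=\Bigl\lceil\frac{\sigma\log n}{\alpha}\Bigr\rceil,\qquad R_0=\lfloor n^{\sigma/4}\rfloor,\qquad \sP=\{\text{primes in }[p_0,2p_0]\}.
\]

For the coarse pair we need two more terms. A mark $s$ is \emph{spoiled} in either of two cases:
\begin{itemize}
\item it is not clean;
\item one of $g_{s-1},g_s$ equals $b^{\pm j}$, and some other $H$-syllable between the sites $s-3R_*$ and $s+3R_*$ contains $b^{\pm\lceil j/2\rceil}$.
\end{itemize}
An \emph{anchor} is an unspoiled mark $s$ with $g_{s-1}=g_*$, $i_s=p_*$ and $g_s=b^j$.

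A class with $\ell\le n$ is \emph{typical} if it satisfies (T1)--(T5) below.

\medskip
(T1) It has at least $c_1n$ letters, and each syllable has at most $\log^2n$ letters.

(T2) Any $3DR_*$ consecutive sites include fewer than $D$ with $|i_s|\ge p_*$. Any $3DR_0$ consecutive sites include fewer than $D$ with $|i_s|\ge p_0$.

\medskip\noindent
Given (T1) and (T2), fix any of our pairs and group the marks into clusters, joining marks at distance at most $3R$. Each cluster has fewer than $D$ marks. Extending the clusters by $R$ sites on each side gives disjoint blocks, which we call \emph{standard}. A clean mark is alone in its standard block.

\medskip
(T3) For the coarse pair there are at least $n^{0.03}$ anchors and at most $n^{0.02}$ spoiled marks.

(T4) For each fine pair, any $\lceil n^{4\sigma}\rceil$ consecutive sites include a clean mark.

(T5) For each fine pair, the root of a clean mark is not close to any root of another standard block.

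\begin{theorem}\label{typ}
All but a proportion $O(n^{-A})$ of the classes with $\ell\le n$ are typical.
\end{theorem}

\paragraph{Proof.} We apply $(\ast)$ to each condition, assuming the earlier ones. A syllable ends within its next two letters with conditional probability bounded below, and this gives (T1). For the pair under discussion put $L=\lceil8R\log^2n\rceil$. By (T1), any $3R+1$ consecutive sites, with their $H$-syllables, occupy at most $L$ letters.

\paragraph{Step 1. Upper bounds.} For a set $\sU$ of words put $\nu(\sU)=\sum_{u\in\sU}\nu[u]$. By successive conditioning, the probability that $D$ disjoint occurrences of words of $\sU$ begin among $\Lambda$ consecutive positions, somewhere in the first $N$ letters, is
\begin{equation}\label{up}
\ll N\bigl(\Lambda\,\nu(\sU)\bigr)^D.
\end{equation}
This is $O(n^{-A-2})$ whenever $\Lambda\nu(\sU)\le n^{-\sigma/2}$. Taking $\Lambda=DL$, with $\sU=\{a^{\pm p_*}\}$ or $\{a^{\pm p_0}\}$, gives (T2).

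Each spoiled mark meets a subword of one of two kinds, with its two ends in either order and at most $L$ letters between them:
\begin{itemize}
\item one end is $a^{\pm p_*}$ and the other is $a^{\pm\lceil p_*/2\rceil}$;
\item one end is $a^{\pm p_*}b^{\pm j}$ or $b^{\pm j}a^{\pm p_*}$, and the other is $b^{\pm\lceil j/2\rceil}$.
\end{itemize}
The set $\sU$ of these words has $\nu(\sU)\ll L(n^{-9/8}+n^{-21/20})\le n^{-1.03}$. By (\ref{up}) with $\Lambda=N$, we may assume that there are fewer than $D$ disjoint occurrences. A maximal disjoint family meets every occurrence. So there are $O(L)$ spoiled marks, which is less than $n^{0.02}$ for large $n$.

\paragraph{Step 2. Lower bounds.} For the coarse pair, call a word \emph{quiet} if its runs of $a^{\pm1}$ are shorter than $p_*/2-2$ and its runs of $b^{\pm1}$ are shorter than $j/2-2$. Given the past, the next $L$ letters are quiet with probability $1-O(Ln^{-1/10})\ge\frac12$.

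Consider a stretch consisting of $L$ quiet letters, a connecting letter, the word $a\,g_*a^{p_*}b^ja$, and $L$ more quiet letters. It contains an anchor, and its conditional probability is $\gg n^{-0.95}$. There is room for $n^{0.99-o(1)}$ disjoint stretches. The number of successes dominates a binomial variable of mean $n^{0.04-o(1)}$, so Chernoff's bound completes (T3).

For a fine pair, use the word $b\,a^pb$, and require only that runs of $a^{\pm1}$ be shorter than $p/2-2$. Quietness now fails with probability $O(Ln^{-\sigma/2})=o(1)$. A stretch succeeds with conditional probability $\gg n^{-2\sigma}$, and $n^{4\sigma}$ letters contain at least $n^{3\sigma}$ stretches. This gives (T4).

\paragraph{Step 3. Separation of roots.} Fix a fine pair and suppose that (T5) fails. The window of the clean mark is disjoint from the subword $u$ that determines the continuant of the other block. Fix $u$, one of its fewer than $D$ roots, and the part $u'$ of the window up to and including the marked syllable.

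Take two clean windows that begin with $u'$ and have roots close to the chosen root. They have the same $\xi^-$. By Lemma~\ref{clean}(1), they agree on the right to depth at least $h/2-1$. Thus $u'$ must be followed by a prescribed word of at least $h-2$ letters.

Rotate so that $u$ comes first, and sum over $u$, $u'$ and the position of $u'$. Since $\sum_{|u|\le N}\nu[u]=N+1$, the probability is $\ll n^3(1-c_0)^{h-2}$. Here $h=R_0/D$ grows like a power of $n$, so this is negligible even after summing over $\sP$.\bsq

\section{Reconstructing a Word from Its Trace}

\begin{theorem}\label{recon}
Let $n$ be sufficiently large, and let $w,w'$ be typical and trace equivalent. Then $w'$ is conjugate to $w^{\pm1}$ or, when $r=2$, to $\rev w^{\,\pm1}$.
\end{theorem}

\paragraph{Proof.} By Lemma~\ref{trace}, the words have the same number $m$ of sites, and $Z_w,Z_{w'}$ have the same roots. We may invert $w'$, or reverse it if $r=2$. These operations preserve (T1), (T2) and the set of spoiled marks, and we use nothing else about $w'$.

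Steps 1--3 use the coarse pair to find a long segment common to the two words. Step 4 uses a fine pair to show that this segment cannot end.

\paragraph{Step 1. Some anchor of $w$ has a root close to that of an unspoiled mark of $w'$.}
By Lemma~\ref{count}, the roots of the standard blocks of $w$ can be paired with those of $w'$ so that paired roots are close. A block has as many roots as marks, and an unspoiled mark is alone in its block. So by (T3), at most $n^{0.02}$ of the roots for $w'$ fail to be roots of unspoiled marks. Since $w$ has at least $n^{0.03}$ anchors, the claim follows.

Number both of the marks so obtained as site $0$. After inverting $w'$ if necessary, $i_0=i'_0=p_*$.

\paragraph{Step 2. We may assume that $g'_{-1}=g_*$ and $g'_0=b^j$.}
Take residues in (\ref{bal}). Since $\zeta^{2p_*}=1$, we get
\[
x_{g'_0}-x_{(g'_{-1})^{-1}}=x_{b^j}-x_{g_*^{-1}}.
\]
By Lemma~\ref{first} the claim holds, except possibly when $r=2$ and the two syllables are interchanged. In that case reverse $w'$. The roots remain close by Lemma~\ref{clean}(2).

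Both marks are unspoiled. So in both windows, every $H$-syllable other than $g_0=g_0'$ has all its $b$-exponents smaller than $j/2$ in absolute value.

\paragraph{Step 3. The words agree to depth at least $h/2-1$ on both sides.}
Suppose not. By Lemma~\ref{clean}(1), one of $\xi^+-\xi'^+$ and $\xi^--\xi'^-$ has valuation less than $h-1$. By (\ref{bal}), the two then have the same valuation and the same leading coefficient. In particular both depths are less than $R_*-1$, and Lemma~\ref{euclid} computes both leading coefficients.

The coefficient on the right contains the factor $C_0^{-2}=C_{b^j}^{-2}$. It comes from the product in (\ref{wr}) if the depth is positive, and from Lemma~\ref{euclid}(2) if the depth is zero. By (\ref{diffx}), each other factor on either side is a nonzero complex number or some $C_g^{\pm1}$. Here $g\ne1$ is an $H$-syllable of one of the windows other than $g_0$, or the inverse of one, or a quotient of two of these. We obtain an identity in $\kappa$,
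\begin{equation}\label{cyc}
C_{b^j}^2=\text{const}\cdot\prod C_g^{\pm1},\qquad \text{const}\ne0,
\end{equation}
in which each $g$ is nontrivial and has all its $b$-exponents smaller than $j$ in absolute value.

Each such $g$ remains nontrivial in the quotient $(\ZZ/j\ZZ)*F_{r-2}$ of $H$ given by $b^j=1$. By the ping-pong lemma this quotient embeds in $PSL_2(\CC)$. Conjugate the embedding so that no nontrivial element fixes $\infty$, and lift the generators of $H$ to $SL_2(\CC)$. At this representation $C_{b^j}=0$, while every $C_g$ in (\ref{cyc}) is nonzero. This is a contradiction.

\paragraph{Step 4. The words agree everywhere.}
Extend both words periodically. Let $[s_-,s_+]$ be the largest interval containing $0$ on which the exponents, and the $H$-syllables between them, agree. By Step 3,
\begin{equation}\label{long}
s_+-s_-\gg n^{10\sigma}.
\end{equation}
If the interval has more than $m$ sites, the cyclic words are equal and we are done. Suppose that it has at most $m$.

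We first choose a prime. By (T2), the two words together have fewer than $4D$ sites with $|i_s|\ge p_0$ within distance $3R_0$ of $s_-$ or $s_+$. A nonzero integer of size at most $2\log^2n$ has at most two prime factors in $\sP$, and $|\sP|\to\infty$. So by (T1) there is a $p\in\sP$ with these properties:
\begin{itemize}
\item neither word has a mark within distance $3R_0$ of $s_-$ or $s_+$;
\item the exponents of the two words at site $s_++1$ are equal or incongruent modulo $p$.
\end{itemize}
From now on we use the fine pair $(p,R_0)$.

By (T4), $w$ has a clean mark to the left of $s_+$, at a distance between $n^{4\sigma}$ and $3n^{4\sigma}$. Renumber it as site $0$. The depths of agreement at this site satisfy
\begin{equation}\label{depths}
n^{4\sigma}\le k_+\le3n^{4\sigma},\qquad k_-\gg n^{10\sigma},\qquad k_++k_-<m,
\end{equation}
by (\ref{long}). So it is also a clean mark of $w'$, with the same root $z_0$.

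By (T5) and Lemma~\ref{count}, $Z_w$ has exactly one root $z$ close to $z_0$. The same is then true of $Z_{w'}$. Applying Lemma~\ref{count} to $w'$, we see that no other standard block of $w'$ has a root close to $z_0$ either. By (\ref{val}), in both words every standard block $I$ other than the one at $0$ satisfies $v(K(I)(z))\le R_0$.

Take $M=m-1$ and evaluate everything at $z$. In each word, cut $[1,m-1]$ into these blocks and single unmarked sites. Lemma~\ref{glue} shows that $K[1,m-1]\ne0$. By (\ref{schur}) we conclude that $\Phi=\Phi'=0$, and so
\begin{equation}\label{eqv}
v(\xi^+-\xi'^+)=v(\xi^--\xi'^-).
\end{equation}

We estimate both sides by (\ref{wr}). Let $k=k_+$. By the choice of $p$, the sites $k$, $k+1$ and $k+2$ are single pieces in both words. By (\ref{rec}) and the last assertion of Lemma~\ref{glue}, the residue hypothesis of Lemma~\ref{euclid} holds. Moreover
\[
G_1\cdots G_k=\frac{K[1,m-1]}{K[k+1,m-1]},
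\]
and its valuation is the sum of the $v(K(I))$ over the blocks inside $[1,k]$. Each block has more than $2R_0$ sites and contributes at most $R_0$. This valuation therefore lies between $0$ and $k/2$. The same statements hold for $w'$, and on the left with $k=k_-$.

On the right, the words do not agree to depth $k_++1$. By the choice of $p$, case (1) or case (2) of Lemma~\ref{euclid} applies, and
\[
v(\xi^+-\xi'^+)\le2k_++1.
\]
On the left,
\[
v(\xi^--\xi'^-)\ge2k_--\tfrac12k_--\tfrac12k_-=k_-.
\]
With (\ref{eqv}) these give $k_-\le2k_++1$, which contradicts (\ref{depths}) for large $n$.\bsq

\medskip
We can now deduce the results of \S2.

\paragraph{Proof of Theorem \ref{main}.}
Trace equivalent words have the same length $\ell$. For translation length this is clear. For word length, send the generators to conjugates of $\operatorname{diag}(t,t^{-1})$ having $2r$ distinct eigenlines. The trace of a cyclically reduced word then has degree in $t$ equal to its number of letters.

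By Theorem~\ref{recon}, a typical class that is not rigid is trace equivalent to some class that is not typical. The latter also has $\ell\le n$. By the same theorem, it is trace equivalent to at most four typical classes. So the number of nonrigid classes with $\ell\le n$ is at most five times the number that are not typical. Apply Theorem~\ref{typ}.\bsq

\paragraph{Proof of Theorem \ref{surf}.}
The functions $\tau_w$ generate an integral domain of transcendence degree $3r-3$ over $\QQ$. As $X$ is generic, evaluation at its holonomy is injective on this ring. By (\ref{cosh}), two classes of equal length have $\tau_w=\pm\tau_{w'}$ identically, and the trivial representation shows that the sign is $+$. The holonomy is convex cocompact, so Theorem~\ref{main} applies. Apart from a proportion $O(n^{-A})$, a geodesic $w$ shares its length with no other, except for $\rev w$ when $r=2$.

It remains to discard the proper powers and, for $r=2$, the classes with $\rev w$ conjugate to $w^{\pm1}$. For such a word with $N$ letters, some nontrivial rotation or reflection of the cycle carries every letter to itself or every letter to its inverse. Once this symmetry is fixed, at least $N/2-1$ letters are determined by earlier ones. The probability is thus $O(N(1-c_0)^{N/2})$, and $(\ast)$ proves (1).

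By the prime geodesic theorem for convex cocompact surfaces \cite{La89}, the number of unoriented closed geodesics of length at most $n$ is asymptotic to $e^{\delta n}/(2\delta n)$. Together with (1), this gives (2).\bsq

\section{Concluding Remarks}

Does Theorem~\ref{surf} hold for closed surfaces? One expects multiplicity $2$ in genus two, from the hyperelliptic involution, and multiplicity $1$ in higher genus. Our proof uses the free splitting $F_r=\langle a\rangle*H$ to supply the parameter $\ep$. A twist along a simple closed curve is the natural substitute, but we have no analogue of Lemma~\ref{first} in that setting. Surfaces of finite area with cusps are not covered either, since their boundary traces cannot vary.

The true proportion of nonrigid words is also unknown. It is at least exponentially small, because nonrigid words exist, and it seems likely to be exponentially small. Our argument cannot show this, since it relies on syllables of length about $\log n$, and these may be absent with larger probability.

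Finally, one may ask which surfaces with algebraic traces satisfy the conclusion of Theorem~\ref{surf}. For these, equal lengths need not come from a polynomial identity, and the method gives no information. The exceptional algebraic parameters in \cite{LR05} arise for the same reason.

\end{document}
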